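\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BD}{\mathbb D}
\newcommand{\CK}{\mathcal K}
\newcommand{\CT}{\mathcal T}
\newcommand{\D}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Harmonic extensions of continuous maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for all $n,m\ge1$, a continuous map $\BS^n\to\BS^m$ extends to a harmonic map $\BH^{n+1}\to\BH^{m+1}$ if and only if it is not constant.
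\end{abstract}

\maketitle

\section{Introduction}

View the sphere $\BS^n$ as the boundary at infinity of the real hyperbolic space $\BH^{n+1}$. A map $F\colon\BH^{n+1}\to\BH^{m+1}$ \emph{extends} a map $f\colon\BS^n\to\BS^m$ if the two together form a continuous map between the compactified spaces. Pankka and Souto \cite{PS} proved that, for $n\ge2$, non-constant quasiregular selfmaps of $\BS^n$ have harmonic extensions. In this paper we determine exactly which boundary maps have one:

\begin{sat}\label{main}
Let $n,m\ge1$. A continuous map $f\colon\BS^n\to\BS^m$ has a harmonic extension $h\colon\BH^{n+1}\to\BH^{m+1}$ if and only if it is not constant.
\end{sat}

The theorem applies for instance to all homeomorphisms of $\BS^n$, to Peano curves, and to maps which are constant outside a small ball.

The existence problem for continuous boundary values is stated explicitly by Duc and Truong \cite{DT}, who obtain approximate solutions. Li and Tam \cite{LT1,LT2} solved it for $C^1$ maps with nowhere vanishing energy density, and Shi, Tam and Wan \cite{STW} allowed certain singularities. Quasisymmetric and quasiconformal homeomorphisms, the subject of the Schoen conjecture and of its generalisation by Li and Wang, were treated by Markovic \cite{M1,M2} and Lemm--Markovic \cite{LM}. Benoist and Hulin \cite{BH1,BH2} then found harmonic maps at bounded distance from quasi-isometric embeddings. Their method underlies \cite{PS}, and general criteria in the same spirit are due to To\v si\'c \cite{Tosic} and Riestenberg--Smillie \cite{RS}. All of these need quantitative control of the given map. The closest result without such control is the recent theorem of Kalaj and Zhong \cite{KZ}: the boundary maps of harmonic diffeomorphisms of $\BH^2$ onto itself are, among continuous maps $\BS^1\to\BS^1$, exactly the weakly monotone ones of degree $\pm1$. Theorem \ref{main} has no restriction on the dimensions and no monotonicity assumption. It makes no claim, on the other hand, that $h$ is injective, Lipschitz, or close to a given extension.

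Harmonic extensions are not unique, even for the identity \cite{LT2}. By the maximum principle they all take values in the convex hull of $f(\BS^n)$. For $n\ge2$ this is essentially the only constraint on their behaviour on compact sets:

\begin{sat}\label{dense}
Let $n\ge2$, $m\ge1$, and let $f\colon\BS^n\to\BS^m$ be continuous. Every harmonic map from $\BH^{n+1}$ to the interior of the convex hull of $f(\BS^n)$ is a locally uniform limit of harmonic extensions of $f$.
\end{sat}

To prove these theorems we construct an extension of $f$ whose tension field is integrable. An argument going back to Ding--Wang \cite{DW} and Li--Tam \cite{LT1} then yields a harmonic one. For $n\ge2$ the construction rests on three facts:
\begin{enumerate}
\item There is an extension whose tension is a sum of pulls towards nearby values of $f$.
\item Such tension can be concentrated in small balls, each of which is mapped into a geodesic.
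\item The tension in such a ball can be moved along an arc at arbitrarily small cost.
\end{enumerate}
Repeating (2) and (3) carries the tension off to infinity. Fact (3) is a version of the pushing of poles in Runge's theorem, and its proof uses the duality argument of Lax and Malgrange \cite{Lax,Mal}. It also needs arcs to have zero capacity, so the case $n=1$ requires a different construction.

In Section \ref{sec-harmonic} we deduce both theorems from the existence of extensions with integrable tension. Facts (2) and (3) are proved in Section \ref{sec-moving}, and the construction for $n\ge2$ is completed in Section \ref{sec-proof}. Section \ref{sec-one} deals with $n=1$.

\section*{Notation}

We write $X=\BH^{n+1}$ and $Y=\BH^{m+1}$. For $X$ we use the Poincar\'e ball, and we set $\hat x=x/|x|$ for $x\neq0$. Balls $B(x,r)$, volumes, gradients and Laplacians on $X$ are hyperbolic. For $Y$ we use the Klein ball, so that convex hulls are Euclidean convex hulls and the vector $\xi-y$ at $y\in Y$ points to $\xi\in\BS^m$. The Euclidean distance is $|y-y'|$ and the hyperbolic one is $d(y,y')$.

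The tension field of a smooth map $F\colon X\to Y$ is $\tau(F)$. For $E\subset X$ we put
\[
\CT(F,E)=\int_E\norm{\tau(F)}\,d\vol,\qquad \CT(F)=\CT(F,X),
\]
where the norm is hyperbolic. In coordinates on $Y$ with Christoffel symbols $\Gamma$ we have $\tau(F)=\Delta F+\operatorname{tr}\Gamma_F(dF,dF)$. If $F$ takes values in a totally geodesic submanifold, then $\tau(F)$ is tangent to it. For a curve $c$ in $Y$ and a function $w$,
\begin{equation}\label{chain}
\tau(c\circ w)=c'(w)\,\Delta w+(\nabla_{c'}c')(w)\,|\nabla w|^2 .
\end{equation}

\section{Harmonic extension}\label{sec-harmonic}

The following two propositions are proved in Sections \ref{sec-proof} and \ref{sec-one}.

\begin{prop}\label{prop-high}
Let $n\ge2$. Every non-constant continuous map $f\colon\BS^n\to\BS^m$ has a smooth extension $F$ with $\CT(F)<\infty$. Moreover, given $0<r<1$, $\delta>0$, and a harmonic map $h_0$ from $X$ to the interior of $\conv f(\BS^n)$, one can choose $F$ with $F=h_0$ on $\{|x|\le r\}$ and $\CT(F)<\delta$.
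\end{prop}

\begin{prop}\label{prop-one}
Every non-constant continuous map $f\colon\BS^1\to\BS^m$ has a smooth extension $F$ with $\CT(F)<\infty$.
\end{prop}

We pass from these extensions to harmonic ones as follows.

\begin{lem}\label{correct}
Let $n\ge1$ and let $F$ be a smooth extension of $f$ with $\CT(F)<\infty$. Then $f$ has a harmonic extension $h$ such that the mean of $d(h,F)$ over any ball of radius $1$ is at most $C\,\CT(F)$, where $C=C(n)$.
\end{lem}

\begin{proof}
By Hamilton's theorem \cite{Ham} there is a harmonic map $h_R\colon B(0,R)\to Y$ with the same boundary values as $F$. The distance on $Y$ is jointly convex and $1$-Lipschitz in each variable, so $\Delta\, d(h_R,F)\ge-\norm{\tau(F)}$ wherever $h_R\ne F$. If $g$ is the Green function of $X$, the maximum principle gives
\[
d(h_R(x),F(x))\le\int_X g(x,z)\norm{\tau(F)(z)}\,d\vol(z).
\]
The mean of $g(\cdot,z)$ over a unit ball is bounded by a constant $C$, independently of $z$ and of the ball. Hence the mean of $d(h_R,F)$ over a unit ball $B(x,1)\subset B(0,R)$ is at most $M=C\,\CT(F)$.

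If $S\subset Y$ is closed and convex, then $\dist(h_R,S)$ is subharmonic. The mean value inequality therefore shows that
\begin{equation}\label{convex}
F(B(x,1))\subset S\quad\Longrightarrow\quad\dist(h_R(x),S)\le M .
\end{equation}
Taking balls for $S$, we see that the maps $h_R$ are locally uniformly bounded. By Cheng's gradient estimate \cite{Cheng} and elliptic regularity, a subsequence converges locally uniformly to a harmonic map $h\colon X\to Y$. This map satisfies the bound on means and \eqref{convex}.

If $x\to p\in\BS^n$, then $F(B(x,1))$ eventually lies in any half-space whose closure is a neighbourhood of $f(p)$. When these half-spaces shrink to $f(p)$, so do their $M$-neighbourhoods. Thus $h(x)\to f(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $f$ is not constant, apply Lemma \ref{correct} to the map given by Proposition \ref{prop-high} or \ref{prop-one}. Conversely, suppose that $h$ is a harmonic extension of the constant map $\xi$. For any closed half-space $S$ whose closure is a neighbourhood of $\xi$, the function $\dist(h,S)$ is subharmonic and compactly supported, hence zero. But no point of $Y$ lies in all these half-spaces.
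\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Let $h_0$ be the given map; its existence forces $f$ to be non-constant. Take $F$ as in the second part of Proposition \ref{prop-high}, and $h$ as in Lemma \ref{correct}. Since $d(h,h_0)$ is subharmonic, $d(h(x),h_0(x))\le C\delta$ whenever $B(x,1)\subset\{|z|\le r\}$. Now let $r\to1$ and $\delta\to0$.
\end{proof}

\section{Moving the tension}\label{sec-moving}

In this section $n\ge2$. Geodesics are complete and have unit speed.

\subsection{Concentration}

Suppose that $-\tau(F)$ is a sum of vectors pointing to certain points at infinity. We replace each summand by a truncated pole which runs out along a prescribed geodesic.

\begin{lem}\label{concentrate}
Let $F\colon X\to Y$ be smooth and $a\in X$. Suppose that $-\tau(F)(a)=v_1+\dots+v_J$, where $v_j\neq0$ points to $\xi_j\in\BS^m$, and let $\gamma_j$ be any geodesic with an endpoint at $\xi_j$. Let $\eta>0$. For every sufficiently small $r$ there are disjoint closed balls $D_1,\dots,D_J$ in $B=B(a,r)$ and a smooth map $F'$, equal to $F$ outside a compact subset of $B$, such that
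\begin{enumerate}
\item $F'$ maps a neighbourhood of $D_j$ into $\gamma_j$;
\item $\CT(F',B\setminus\bigcup D_j)\le\eta\vol(B)$;
\item $F'(B)$ is within Euclidean distance $\eta$ of $\conv(\{F(a)\}\cup\bigcup\gamma_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $J=0$, take $F'=F$. Otherwise use normal coordinates on $Y$ centred at $F(a)$. Then $F(a)=0$, $\Delta F(a)=-\sum v_j$, and $\Gamma_y=O(|y|)$ near $0$. Fix a small $\theta>0$. The symbols $O$ and $o$ refer to $r\to0$ with $\theta$ fixed, while $C_0$ denotes constants independent of both.

Choose points $a_1,\dots,a_J$ at distance $\theta r$ from $a$, in fixed distinct directions. Let $\beta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,(1-3\theta)r]$ and to $0$ on $[(1-2\theta)r,\infty)$. With $\alpha(t)$ the area of a sphere of radius $t$ in $X$, set
\[
\psi(t)=\int_t^\infty\frac1{\alpha(u)}\int_u^\infty\beta(u')\alpha(u')\,du'\,du,\qquad \psi_j=\psi(d(\cdot,a_j)).
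\]
Then $\psi_j\ge0$ has compact support in $B$, tends to $\infty$ at $a_j$, and satisfies $\Delta\psi_j=\beta(d(\cdot,a_j))$ elsewhere. Moreover
\[
\alpha(t)|\psi'(t)|\le\vol(B),\qquad \psi(t)=O(r^{n+1}t^{1-n}),\qquad \psi'(t)=O(r^{n+1}t^{-n}).
\]

Define $s$ by $s^{n-1}=r^{n+1/2}$, so that $s=o(r)$. Let $\chi_j$ be a cut-off function, equal to $1$ on $B(a_j,2s)$ and supported in $B(a_j,3s)$, with $|\nabla\chi_j|=O(s^{-1})$ and $|\Delta\chi_j|=O(s^{-2})$. On $B^*=B\setminus\bigcup B(a_j,s)$ define
\[
F'=F+\sum_j\psi_jv_j-\sum_j\chi_jP_j,\qquad\text{where } P_j=F+\sum_{i\ne j}\psi_iv_i .
\]
On $B(a_j,3s)$ we have $P_j=O(r)$, $dP_j=O(1)$ and $\Delta P_j=O(1)$. It follows that
\[
\int|\Delta(\chi_jP_j)|=O(rs^{n-1})=o(r^{n+1}),\qquad \sup_{B^*}|F'|=O(r^{1/2}),
\]
and that
\[
\int_{B^*}|dF'|^2=O(r^{n+1}+r^{2n+2}s^{1-n}+r^2s^{n-1})=O(r^{n+1}).
\]
So the Christoffel term of $\tau(F')$ has integral $o(r^{n+1})$ over $B^*$. The function $\Delta F+\sum v_j\Delta\psi_j$ is bounded by $C_0$ on $B^*$, and is $o(1)$ on $B^*\cap B(a,(1-4\theta)r)$. Altogether
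\begin{equation}\label{outer}
\CT(F',B^*)\le(C_0\theta+o(1))\vol(B).
\end{equation}

Near $\D B(a_j,s)$ we have $F'=\psi_jv_j$. To continue inside, use an upper half-space model in which $\xi_j=\infty$ and $F(a)=(0,1)$, and let $\gamma_j$ be the vertical line over $u_j\in\BR^m$. Fix a smooth function $\kappa$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put
\[
c_j(t)=\bigl(\kappa(t-T)\,u_j,\ e^{\norm{v_j}t}\bigr).
\]
This curve equals $\exp_{F(a)}(tv_j)$ for $t\le T$, and runs along $\gamma_j$ for $t\ge T+1$. Its acceleration vanishes outside $[T,T+1]$. Both the acceleration and the distance from $c_j(t)$ to $\exp_{F(a)}(tv_j)$ are at most a constant times $e^{-\norm{v_j}T}$. We fix $T\ge1$, independent of $r$, so that both are less than $\theta$.

Let $\lambda$ be a smooth non-decreasing function which is the identity on $(-\infty,T+2]$ and is eventually constant. On $B(a_j,s)$ define $F'=c_j\circ\lambda\circ\psi_j$. This is smooth at $a_j$, and for small $r$ it agrees with the earlier definition near $\D B(a_j,s)$. The ball $D_j=\{\psi_j\ge T+2\}$ satisfies (1). By \eqref{chain} and the coarea formula,
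\[
\CT(F',B(a_j,s)\setminus D_j)\le O(s^{n+1})+\theta\int_T^{T+1}\Bigl(\int_{\{\psi_j=t\}}|\nabla\psi_j|\Bigr)dt\le(\theta+o(1))\vol(B).
\]
Together with \eqref{outer} this gives (2), once $\theta$ and then $r$ are small. Property (3) holds because $F'(B^*)$ is close to $F(a)$ and $c_j([0,\infty))$ is close to the ray from $F(a)$ to $\xi_j$.
\end{proof}

\subsection{Transport}

For maps into a geodesic the tension is linear, and this allows us to move it.

\begin{lem}\label{transport}
Let $F\colon X\to Y$ be a smooth map sending a neighbourhood of a closed ball $D$ into a geodesic $\gamma$. Let $\sigma$ be a smooth compact arc from $D$ to a point $b\notin D$, let $V$ be a neighbourhood of $D\cup\sigma$, and let $\delta>0$. Then there are an arbitrarily small open ball $D'$ centred at $b$, a compact set $Z$ with $D\cup D'\subset Z\subset V$, and a smooth map $F'$ equal to $F$ outside $Z$, such that
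\[
F'(D')\subset\gamma,\qquad \CT(F',Z\setminus D')<\delta,\qquad F'(x)\in\conv(\{F(x)\}\cup\gamma)\text{ for all }x.
\]
\end{lem}

\begin{proof}
Let $U$ be the Green potential of arc length on $\sigma$. It is harmonic off $\sigma$ and tends to $0$ at infinity. Since $\dim X\ge3$, it tends to $\infty$ at $\sigma$. Its flux through a regular level set is the length $L$ of $\sigma$, so $\int_{\{T<U<2T\}}|\nabla U|^2=TL$. Put $\chi=\kappa(U/T-1)$, where $\kappa\colon\BR\to[0,1]$ is a step function as in the previous proof. Then $\chi=1$ near $\sigma$, the support of $\chi$ shrinks to $\sigma$ as $T\to\infty$, and
\[
\int\bigl(|\nabla\chi|^2+|\Delta\chi|\bigr)=O(1/T).
\]
Let $\pi\colon Y\to\gamma$ be the nearest point projection and set, in the Klein model,
\[
F_1=(1-\chi)F+\chi\,\pi\circ F .
\]
On $\supp\chi$ this map takes values in a fixed compact subset of $Y$. Hence $\norm{\tau(F_1)}\le C(1+|\nabla\chi|^2+|\Delta\chi|)$ there, with $C$ independent of large $T$. Fix $T$ so large that $\supp\chi\subset V$ and $\CT(F_1,\supp\chi)<\delta/2$.

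There is a connected open neighbourhood $N\Subset V$ of $D\cup\sigma$ such that $F_1=\gamma\circ w$ near $\overline N$, for a smooth function $w$. Let $D'\Subset N$ be any ball centred at $b$. We claim that the restrictions of the functions $\Delta\phi$, with $\phi\in C_c^\infty(N)$, are dense in $L^1(N\setminus D')$. Indeed, a bounded function on $N\setminus D'$ which annihilates them all becomes, when extended by zero to $D'$, a weakly harmonic function on $N$. It vanishes on $D'$, hence everywhere by analyticity. The claim follows from the Hahn--Banach theorem.

Choose $\phi$ with $\int_{N\setminus D'}|\Delta(w+\phi)|<\delta/2$. Let $F'=\gamma\circ(w+\phi)$ on $N$ and $F'=F_1$ elsewhere. By \eqref{chain}, the lemma holds with $Z=D\cup\overline{D'}\cup\supp\chi\cup\supp\phi$.
\end{proof}

\section{Proof of Proposition \ref{prop-high}}\label{sec-proof}

For $p\in\BS^n$ and $\varepsilon>0$, let $N(p,\varepsilon)$ be the component containing $p$ of the open set $\{q:|f(q)-f(p)|<\varepsilon\}$. Note that
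\begin{equation}\label{nonconstant}
f\text{ is not constant on }N(p,\varepsilon).
\end{equation}
Otherwise this component would be both open and closed in $\BS^n$, and $f$ would be constant.

Fix radii $0<r_1<r_2<\cdots$ tending to $1$, and let $\Omega_k=\{r_k<|x|<r_{k+1}\}$. A non-increasing sequence of positive numbers $\varepsilon_k\to0$ will be chosen in a moment. We call a pair $(F,E)$ \emph{$k$-admissible} if $F\colon X\to Y$ is smooth, $E$ is an open subset of $\bigcup_{j\ge k}\Omega_j$, and the following holds:
\begin{quote}
for $x\in E\cap\Omega_j$, the vector $-\tau(F)(x)$ is a finite, possibly empty, sum of non-zero vectors pointing to points of $f(N(\hat x,\varepsilon_j))$.
\end{quote}
The \emph{defect} of the pair is $\CT(F,X\setminus E)$.

\subsection{The first extension}

\begin{lem}\label{start}
For a suitable sequence $(\varepsilon_k)$ there is a $1$-admissible pair $(F_1,E_1)$ with finite defect such that $F_1$ extends $f$. If $h_0$ is as in Proposition \ref{prop-high}, we may arrange that $F_1=h_0$ on $\{|x|\le r_1\}$ and that the defect is zero.
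\end{lem}

\begin{proof}
Take a locally finite cover of $X$ by balls $B(x_i,1)$ with $x_i\ne0$, and a smooth partition of unity with $\{\varphi_i>0\}=B(x_i,1)$. Put $q_i=\hat x_i$. By \eqref{nonconstant} there is $q_i'\in N(q_i,1-|x_i|)$ with $f(q_i')\ne f(q_i)$. Define
\[
F_1=\sum_i\varphi_i\,\frac{f(q_i)+f(q_i')}2 .
\]
This is a smooth map to the open ball $Y$, and it extends $f$.

Let $x\in\Omega_k\cap B(x_i,1)$. The union of $N(q_i,1-|x_i|)$ with a shortest arc from $q_i$ to $\hat x$ is connected, and the diameter of its image under $f$ tends to $0$ uniformly as $k\to\infty$. We can thus choose $(\varepsilon_k)$ so that $q_i,q_i'\in N(\hat x,\varepsilon_k)$ for all such $x$ and $i$.

Let $E_1$ be $\bigcup\Omega_k$ with the spheres $\D B(x_i,1)$ removed. Near a point $x\in E_1$ the finite set $S=\{f(q_i),f(q_i'):\varphi_i>0\}$ is constant, and $F_1$ takes values in the relative interior of $\conv S$. So $\tau(F_1)(x)$ is tangent to the affine span of $S$, and every vector tangent to this span is a non-negative combination of the vectors $\xi-F_1(x)$ with $\xi\in S$. Hence the pair is $1$-admissible. Its defect is $\CT(F_1,\{|x|\le r_1\})<\infty$.

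For the last statement replace $F_1$ by $\chi h_0+(1-\chi)F_1$. Here $\chi\colon X\to[0,1]$ is smooth, equals $1$ near $\{|x|\le r_1\}$, and is positive exactly on a relatively compact ball. Remove the boundary of this ball from $E_1$, and take $\varepsilon_k\ge3$ for the finitely many $\Omega_k$ which meet it, so that $N(p,\varepsilon_k)=\BS^n$ for these $k$. Where $\chi>0$, the new map has values in the interior of $\conv f(\BS^n)$. At such values every vector is a sum of vectors pointing to $f(\BS^n)$.
\end{proof}

\subsection{Clearing a shell}

\begin{lem}\label{step}
Let $(F,E)$ be $k$-admissible with finite defect, and let $\delta>0$. There is a $(k+1)$-admissible pair $(F',E')$, whose defect exceeds that of $(F,E)$ by less than $\delta$, such that $F'=F$ outside $\{r_k<|x|<r_{k+2}\}$ and
\begin{equation}\label{drift}
|F'(x)-f(\hat x)|\le|F(x)-f(\hat x)|+4\varepsilon_k\qquad\text{for all }x\ne0 .
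\end{equation}
\end{lem}

\begin{proof}
For $a\in E\cap\Omega_k$ write $-\tau(F)(a)=\sum v_j$, where $v_j\neq0$ points to $f(q_j)$ and $q_j\in N(\hat a,\varepsilon_k)$. By \eqref{nonconstant} there is $q_j'\in N(q_j,\varepsilon_{k+1}/2)$ with $f(q_j')\ne f(q_j)$. Let $\gamma_j$ be the geodesic joining these two values. It lies within Euclidean distance $2\varepsilon_k$ of $f(\hat a)$.

Fix $\eta<\min\{\varepsilon_k,\delta/(3\vol\Omega_k)\}$. Lemma \ref{concentrate} applies with these data to all small balls centred at $a$. We only consider balls whose closure lies in $E\cap\Omega_k$ and on which both $F$ and $x\mapsto f(\hat x)$ have Euclidean oscillation less than $\varepsilon_k$. By Vitali's covering theorem there are finitely many disjoint such balls $B_i$ with
\[
\CT\bigl(F,(E\cap\Omega_k)\setminus\textstyle\bigcup B_i\bigr)<\delta/3 .
\]
Modify $F$ in each $B_i$ by Lemma \ref{concentrate}, and call the result $\tilde F$. Property (3) of that lemma shows that $\tilde F$ satisfies \eqref{drift}. We have obtained finitely many disjoint closed balls $D_l\subset E\cap\Omega_k$ such that
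\begin{equation}\label{cleared}
\CT\bigl(\tilde F,(E\cap\Omega_k)\setminus\textstyle\bigcup D_l\bigr)<2\delta/3 .
\end{equation}
Each $D_l$ comes with the centre $a_l$ of the ball $B_i$ containing it, with points $q_l,q_l'$, and with a geodesic $\gamma_l$.

Choose distinct points $b_l\in\Omega_{k+1}$ with $\hat b_l=q_l$. Since $N(\hat a_l,\varepsilon_k)$ is open and connected, we can join $D_l$ to $b_l$ by a path in $\{r_k<|x|<r_{k+2}\}$ along which $|f(\hat x)-f(\hat a_l)|<\varepsilon_k$. Whenever this path meets one of the other balls $D_{l'}$, we reroute it around that ball, close to its boundary. The new path lies in the open set
\[
V_l=\{x:\ r_k<|x|<r_{k+2},\ |f(\hat x)-f(\hat a_l)|<2\varepsilon_k\}.
\]
As $\dim X\ge3$, a small perturbation gives smooth arcs $\sigma_l$ for which the compact sets $D_l\cup\sigma_l\subset V_l$ are pairwise disjoint.

Apply Lemma \ref{transport} in disjoint neighbourhoods of these sets, contained in the respective $V_l$. We obtain a map $F'$, compact sets $Z_l$ and balls $D_l'$ with
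\begin{equation}\label{tubes}
\sum_l\CT(F',Z_l\setminus D_l')<\delta/3 .
\end{equation}
We take $D_l'$ so small that it lies in $\Omega_{k+1}$ and that $\hat x\in N(q_l,\varepsilon_{k+1}/2)$ for $x\in D_l'$. For $x\in V_l$ the geodesic $\gamma_l$ is within $4\varepsilon_k$ of $f(\hat x)$, so $F'$ still satisfies \eqref{drift}. Set
\[
E'=\Bigl(E\setminus\bigl(\Omega_k\cup\textstyle\bigcup Z_l\bigr)\Bigr)\cup\textstyle\bigcup D_l' .
\]
On the first of these two open sets $F'=F$. At $x\in D_l'$ the tension of $F'$ is tangent to $\gamma_l$, so $-\tau(F')(x)$ vanishes or points to $f(q_l)$ or $f(q_l')$. Both $q_l$ and $q_l'$ belong to $N(q_l,\varepsilon_{k+1}/2)$, which is contained in $N(\hat x,\varepsilon_{k+1})$. Thus $(F',E')$ is $(k+1)$-admissible. The bound on its defect follows from \eqref{cleared} and \eqref{tubes}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-high}]
Take $r_1=r$ if $r$ is given. Starting from Lemma \ref{start}, apply Lemma \ref{step} repeatedly to get $k$-admissible pairs $(F_k,E_k)$, allowing the defect to grow by less than $2^{-k-1}\delta$ in step $k$. The maps $F_k$ are eventually constant in $k$ on every compact set, so they have a smooth limit $F$. On $\{|x|\le r_k\}$, which is disjoint from $E_k$, we have $F=F_k$. Hence $\CT(F)$ exceeds the defect of $(F_1,E_1)$ by less than $\delta$, and $F=F_1$ on $\{|x|\le r_1\}$.

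The value at a point of $\overline\Omega_k$, for $k\ge2$, changes only in steps $k-1$ and $k$. So \eqref{drift} gives
\[
|F(x)-f(\hat x)|\le|F_1(x)-f(\hat x)|+8\varepsilon_{k-1}\qquad\text{on }\overline\Omega_k .
\]
It follows that $F$ extends $f$.
\end{proof}

\section{Dimension $n=1$}\label{sec-one}

We now prove Proposition \ref{prop-one}, using the fact that in dimension two $\CT$ depends only on the conformal structure of the domain. We inscribe infinitely many ideal triangles in the curve $f$ and glue harmonic maps onto these triangles along long flat strips. The lengths of the strips are then chosen so that the resulting surface is the disk, with the right boundary correspondence.

Harmonic maps of the plane asymptotic to finite twisted ideal polygons were constructed by Gupta and Sau \cite{GS}, and surfaces made of half-planes appear in Gupta--Wolf \cite{GW}. The idea of attaching half-planes to a tree and then straightening quasiconformally is borrowed from Bishop \cite{Bishop}.

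We regard $f$ as a $1$-periodic map on $\BR$. A dyadic interval $I$ has \emph{generation} $k$ if its length is $2^{-k}$. We only consider $k\ge1$, and we write $v_I$ for the midpoint of $I$.

\subsection{Inscribed triangles}

\begin{lem}\label{dyadic}
There are $c_f>0$ and a strictly increasing function $p$ on the dyadic rationals, with $p(v+1)=p(v)+1$, such that the points $\xi_v=f(p(v))$ have the following properties.
\begin{enumerate}
\item $|\xi_v-\xi_{v'}|\ge c_f2^{-k}$ if $[v,v']$ has generation $k$.
\item The maximum of $\diam f([p(v),p(v')])$ over the intervals $[v,v']$ of generation $k$ tends to $0$ as $k\to\infty$.
\end{enumerate}
In particular, $v\mapsto\xi_v$ is uniformly continuous.
\end{lem}

\begin{proof}
Choose $p(0)<p(\frac12)<p(0)+1$ with $\xi_0\ne\xi_{1/2}$. Suppose that $p$ is defined at the endpoints of $I=[v,v']$. Let $p(v_I)$ be a point of $[p(v),p(v')]$ at which $\min\{|f-\xi_v|,|f-\xi_{v'}|\}$ attains its maximum $\delta_I$. By the intermediate value theorem $\delta_I\ge\frac12|\xi_v-\xi_{v'}|$, which gives (1).

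The connected set $f([p(v),p(v')])$ is covered by two closed balls of radius $\delta_I$, so its diameter is at most $4\delta_I$. Suppose that this diameter is at least $\varepsilon$ and that $I$ has generation $k$. Then $\delta_J\ge\varepsilon/4$ for each of the $k-1$ dyadic intervals $J$ strictly containing $I$. The halves of these $J$ which do not contain $I$ correspond under $p$ to $k-1$ non-overlapping intervals within one period. On each of them $f$ oscillates by at least $\varepsilon/4$. By uniform continuity $k$ is bounded in terms of $\varepsilon$, and (2) follows.
\end{proof}

Let $\mathsf T$ be the trivalent tree whose vertices are the dyadic intervals modulo $1$. Each interval is joined to its two halves, and the two intervals of generation $1$ are joined to each other. Let $e_I$ be the edge at $I$ which does not lead to a half of $I$; its generation is that of $I$. To the vertex $I=[v,v']$ we associate the ideal triangle with vertices $\xi_v,\xi_{v_I},\xi_{v'}$. To the edge $e=e_I$ we associate the geodesic $\gamma_e$ joining $\xi_v$ and $\xi_{v'}$, which is the common side of the triangles at the two ends of $e$.

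Suppose that each edge $e$ is given a length $\ell_e$. For each dyadic $v\in\BR/\BZ$, the edges $e_I$ such that $v$ is an endpoint of $I$ form a line in $\mathsf T$. Glue a Euclidean half-plane $\Pi_v$ isometrically along this line. The result is a flat surface $\Sigma_0$ with cone points at the vertices of $\mathsf T$. It is also a union of strips $\BR\times[0,\ell_e]$, one for each edge $e=\{0\}\times[0,\ell_e]$.

\begin{lem}\label{surface}
Suppose that $\ell_e\ge16^k$ for all edges $e$ of generation $k$. Then there are a Riemann surface $\Sigma$, a quasiconformal homeomorphism $\Lambda\colon\Sigma_0\to\Sigma$, and a smooth map $G\colon\Sigma\to Y$ with integrable tension, such that
\begin{equation}\label{tongue}
|G(\Lambda(\zeta_i))-\xi_{v_i}|\to0\quad\text{whenever }\zeta_i\in\Pi_{v_i}\text{ and }\zeta_i\to\infty\text{ in }\Sigma_0 .
\end{equation}
The dilatation of $\Lambda$ is bounded in terms of $c_f$. For fixed $(\xi_v)$, its Beltrami coefficient on the strip of $e$ depends only on $\ell_e$.
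\end{lem}

\begin{proof}
By \cite{WA,HTTW} there is a harmonic diffeomorphism $H$ from $\mathbb C$ onto an ideal triangle in $\BH^2$ with Hopf differential $z\,dz^2$. The three critical horizontal rays cut $\mathbb C$ into three flat half-planes $\{y\ge0\}$, with the origin at $(0,0)$. Here $x+iy$ is a natural coordinate, scaled so that the pulled back metric is
\[
\cosh^2\!w\,dx^2+\sinh^2\!w\,dy^2,\qquad\text{where } w>0\text{ and } w_{xx}+w_{yy}=\sinh w\cosh w .
\]
The standard estimate (compare \cite{Minsky}) gives $w\le Ce^{-c\varrho}$ at flat distance $\varrho\ge1$ from the origin. Indeed, comparison with a solution of Liouville's equation which blows up on the boundary of a disk bounds $w$ away from the origin, and then $w_{xx}+w_{yy}\ge w$ gives the decay.

Integrating along vertical lines, we see that in each half-plane $H(x,y)$ has a limit $\gamma(x)$ as $y\to\infty$ and, with new constants, that
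\begin{equation}\label{decay}
d(H(x,y),\gamma(x))\le Ce^{-c(|x|+y)} .
\end{equation}
The maps $H(x,y+T)$ converge smoothly to $\gamma(x)$ as $T\to\infty$, so $\gamma$ is a unit speed geodesic. By \eqref{decay} the geodesics of adjacent half-planes are asymptotic, and so they form an ideal triangle.

For each vertex $I=[v,v']$, let $H_I$ be $H$ followed by the isometric embedding $\BH^2\to Y$ which takes the vertices of this triangle, in their cyclic order, to $\xi_v,\xi_{v_I},\xi_{v'}$. Let $e$ be an edge of generation $k$ with ends $I$ and $I'$. The maps $H_I$ and $H_{I'}$ parametrise $\gamma_e$ in opposite directions, say as $\gamma_e(x)$ and $\gamma_e(\lambda_e-x)$. If $\xi,\xi'$ are the endpoints of $\gamma_e$ and $\eta,\eta'$ are the other vertices of the two triangles, then
\[
|\lambda_e|\le C+\left|\log\frac{|\xi-\eta|\,|\xi'-\eta'|}{|\xi'-\eta|\,|\xi-\eta'|}\right|,
\]
since the last term is the distance between the projections of $\eta$ and $\eta'$ to $\gamma_e$. By Lemma \ref{dyadic}, $|\lambda_e|\le C'k$ with $C'$ depending only on $c_f$.

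Take one copy of $\mathbb C$ for each vertex. For each edge $e$, truncate the two corresponding half-planes at $y=\ell_e/2$ and glue them by $(x,y)\mapsto(\lambda_e-x,\ell_e-y)$. This defines $\Sigma$. It is a union of strips $\BR\times[0,\ell_e]$ with cone points at $(0,0)$ and $(\lambda_e,\ell_e)$. The shears $(x,y)\mapsto(x+\lambda_ey/\ell_e,y)$ fit together to give $\Lambda$, and have uniformly bounded dilatation.

Let $G=H_I$ on the piece belonging to $I$, except in the bands $|y-\ell_e/2|\le1$. In such a band we interpolate between $H_I(x,y)$ and $H_{I'}(\lambda_e-x,\ell_e-y)$, using Fermi coordinates about $\gamma_e$ and a fixed cut-off function of $y-\ell_e/2$. Both maps are harmonic with bounded derivative near the band, and so is $(x,y)\mapsto\gamma_e(x)$. By \eqref{decay} and interior elliptic estimates for the difference of two solutions, both differ from $\gamma_e(x)$ in the local $C^2$ norm by at most
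\[
Ce^{-c\ell_e/2}\bigl(e^{-c|x|}+e^{-c|x-\lambda_e|}\bigr).
\]
A bound of the same form therefore holds for $\tau(G)$. The total tension of $G$ is thus at most $C\sum_k2^ke^{-c16^k/2}<\infty$.

On the strip of $e$, the point $G(x,y)$ is at uniformly bounded distance from $\gamma_e(x)$. To check \eqref{tongue}, let $\zeta_i$ lie in the strip of $e_i$, so that $\xi_{v_i}$ is an endpoint of $\gamma_{e_i}$. After passing to a subsequence, there are two cases. Either the generation of $e_i$ tends to infinity, and then the Euclidean diameter of $\gamma_{e_i}$ tends to $0$. Or $e_i$ and $v_i$ are constant, and $\zeta_i$ tends to the end of the strip which corresponds to $\xi_{v_i}$. In both cases \eqref{tongue} holds.
\end{proof}

\subsection{Choosing the lengths}

\begin{lem}\label{comb}
Let $A(s,t)>0$ be a smooth function on $\BR/\BZ\times\BR$ such that $A=1$ for $t\le3$, $A\to\infty$ uniformly as $t\to\infty$, and
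\[
0\le\D_t\log A\le\tfrac15,\qquad|\D_s(1/A)|\le\tfrac1{10}.
\]
Give the cylinder the conformal structure of $A^2ds^2+dt^2$ and add a point at $t=-\infty$. Then there are lengths $\ell_e$ as in Lemma \ref{surface} and a $K_0$-quasiconformal homeomorphism $\Phi$ from this surface onto $\Sigma_0$, such that $\dist(s,v)\le C/A(s,t)$ whenever $\Phi(s,t)\in\Pi_v$. The constants $K_0$ and $C$ are absolute.
\end{lem}

\begin{proof}
For $I$ of generation $k$, let $t_I$ be the first time at which $A(v_I,t)=2^k$. If $J$ is a half of $I$, then $1/A(v_J,t_I)$ differs from $2^{-k}$ by at most $2^{-k}/40$. Hence
\[
t_J\ge t_I+5\log(1.95)\ge t_I+3,
\]
and by induction $t_I\ge3k$.

We draw $\mathsf T$ on the surface, placing the vertex $I$ at $(v_I,t_I)$. The edge to a half $J$ of $I$ goes straight to $(v_J,t_I+1)$, and then vertically to $(v_J,t_J)$. The edge of generation $1$ consists of two vertical rays which meet at $t=-\infty$. We measure lengths on $\mathsf T$ by $|d(e^t)|$. An edge of generation $k$ then has length at least $e^{3k}(1-e^{-3})\ge16^k$.

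The complementary regions are indexed by the dyadic points $v\in\BR/\BZ$, and have the form
\[
O_v=\{(s,t):\ t>t_v,\ L(t)<s<R(t)\}.
\]
Here $t_v=t_I$ if $v=v_I$, and $t_0=t_{1/2}=-\infty$. The boundary of $O_v$ is the line in $\mathsf T$ along which $\Pi_v$ is attached.

At height $t$, the right side of $O_v$ lies on an edge $e_J$ with $J=[v,v+2^{-j}]$. By the monotonicity of $A$ we have $2^{-j}\le1/A(v_J,t)\le(2+\frac1{20})2^{-j}$. Hence $A\asymp2^j$ on $J\times\{t\}$, where $\asymp$ means equality up to absolute factors. The same argument applies on the left, and both intervals contain $v$. With $\mu=\min\{1,t-t_v\}$ we conclude that, throughout $O_v$,
\[
R-L\asymp\mu/A,\qquad|L'|+|R'|\le C/A .
\]
Since $L\le v\le R$, this also gives the bound on $\dist(s,v)$.

Identify $\Pi_v$ with the upper half-plane and define on $O_v$
\[
\Phi(s,t)=(e^t-e^{t_v})\,e^{i\pi\varphi},\qquad\varphi=\frac{s-L(t)}{R(t)-L(t)} .
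\]
We have $\D_t\log(e^t-e^{t_v})\asymp1/\mu$, $A^{-1}\D_s\varphi\asymp1/\mu$, and $|\D_t\varphi|\le C/\mu$. So $\Phi$ has bounded dilatation. It is an isometry on $\D O_v$ for the length $|d(e^t)|$. The maps on the various regions therefore fit together to give a piecewise smooth quasiconformal homeomorphism onto $\Sigma_0$.
\end{proof}

\subsection{The boundary correspondence}

It remains to choose coordinates $(s,t)$ on the disk $\BD$ so that the line $s=v$ ends near $p(v)$ after straightening.

\begin{proof}[Proof of Proposition \ref{prop-one}]
The compositions $\Lambda\circ\Phi$ given by the last two lemmas are $K$-quasiconformal for some $K$ depending only on $c_f$. Consider the $K$-quasiconformal homeomorphisms of $\BD$ which fix $0$ and $1$. Let $\CK$ be the set of their boundary maps, lifted to increasing homeomorphisms of $\BR$ which fix $0$. This set is compact for uniform convergence and closed under inversion \cite{Ahlfors}. For $k\ge2$, fix a finite $1/k$-dense subset $\CK_k\subset\CK$. We carry out a construction for every sequence $q=(q_k)\in\prod_{k\ge2}\CK_k$, and select one sequence at the end.

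\smallskip
\emph{Step 1: orthogonal coordinates.} Write the points of $\BD\setminus\{0\}$ as $e^{2\pi(u+i\theta)}$ with $u<0$, and use the metric $d\theta^2+du^2$. Put $u_k=-1/k$ and $\mathcal R_k=\{u_k\le u\le u_{k+1}\}$. We construct a smooth function $\rho$ without critical points which maps $\mathcal R_k$ onto $[u_k,u_{k+1}]$, and which equals $u$ for $u\le-1$ and near each circle $u=u_k$. We denote by $s$ the function which is constant along the gradient lines of $\rho$ and equals $\theta$ for $u\le-1$. Both $s$ and $\theta$ are lifted to the universal cover when convenient.

Suppose that $\rho$ is defined for $u\le u_k$. For $v\in2^{-k-1}\BZ$, let $\theta_v$ be the point at which the line $s=v$ reaches $u=u_k$. Let $\chi$ increase from $0$ to $1$ on $[u_k,u_{k+1}]$ and be constant near both ends. The arcs
\[
\theta=\alpha_v(u)=(1-\chi(u))\,\theta_v+\chi(u)\,q_{k+1}(p(v))
\]
are pairwise disjoint. On $\mathcal R_k$ set
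\[
\rho=u+\sum_v\frac{\alpha_v'(u)}{1+\alpha_v'(u)^2}\;\omega(\theta-\alpha_v(u)).
\]
Here $\omega$ is smooth with $\omega(0)=0$ and $\omega'(0)=1$. We take its support so small that the summands have disjoint supports. We take its supremum norm so small that, on the support of the $v$-th summand, $\rho$ has positive derivative in $u$ along the curves $\theta-\alpha_v(u)=\text{const}$. Then $\rho$ has the required properties. Along the arc $\alpha_v$ we have
\[
(\D_\theta\rho,\D_u\rho)=\frac{(\alpha_v',1)}{1+\alpha_v'^2},
\]
so this arc is a gradient line. By induction we obtain, for $k\ge2$ and $v\in2^{-k}\BZ$:
\begin{equation}\label{lines}
\text{on }\mathcal R_k\cap\{s=v\},\ \ \theta\text{ lies between }q_k(p(v))\text{ and }q_{k+1}(p(v)).
\end{equation}
We make all choices so that $\rho$ on $\{u\le u_k\}$ depends only on $q_2,\dots,q_k$.

\smallskip
\emph{Step 2: rescaling.} In the orthogonal coordinates $(s,\rho)$ the metric is conformal to $a^2ds^2+d\rho^2$, where $a>0$ is smooth and equals $1$ for $\rho\le-1$. On each set $\{\rho\le u_k\}$ only finitely many functions $a$ occur as $q$ varies. So there is a non-decreasing function $M$ on $[-1,0)$, independent of $q$, such that
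\[
|\D_\rho\log a|+|\D_s(1/a)|+1/a\le M(\rho).
\]
Choose a smooth convex function $Q\ge1$ on $[-1,0)$ with $Q'\ge2M$ and $Q(\rho)\to\infty$ as $\rho\to0$. Put $b(\rho)=\frac1{10}\int_\rho^0e^{-Q}$. By convexity $\int_\rho^0e^{-Q}\le e^{-Q(\rho)}/Q'(\rho)$, and hence
\[
2Mb\le-b'=\tfrac1{10}e^{-Q}\qquad\text{on }[-1,0).
\]
Extend $b$ smoothly to $(-\infty,0)$, with $-\frac1{10}\le b'\le0$ and with $b=1$ near $-\infty$.

Define $t$ by $dt=d\rho/b$, normalised so that $\rho\le-1$ and $b=1$ when $t\le3$. Then $t$ ranges over $\BR$, and the metric is conformal to $A^2ds^2+dt^2$ with $A=a/b$. We have
\[
\D_t\log A=b\,\D_\rho\log a-b'\in[0,\tfrac15],\qquad|\D_s(1/A)|\le\tfrac1{10},
\]
and $1/A\le Mb\to0$ as $t\to\infty$, uniformly in $s$ and in $q$. Lemmas \ref{comb} and \ref{surface} now give a surface $\Sigma_q$, a map $G_q\colon\Sigma_q\to Y$, and a $K$-quasiconformal homeomorphism $\Psi_q=\Lambda\circ\Phi\colon\BD\to\Sigma_q$. By the measurable Riemann mapping theorem there is a unique $K$-quasiconformal homeomorphism $W_q$ of $\BD$, fixing $0$ and $1$, such that $\Psi_q\circ W_q^{-1}$ is conformal.

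\smallskip
\emph{Step 3: choosing $q$.} Fix $T\ge3$. The edges of $\mathsf T$ which meet $\{t\le T\}$ have generation at most $T/3+1$. They all end before a time which is independent of $q$, because $A\to\infty$ uniformly in $q$. Consequently the Beltrami coefficient of $\Psi_q$ on $\{t\le T\}$ depends only on a fixed finite number of the $q_k$. Normalised $K$-quasiconformal maps converge uniformly on $\overline\BD$ when their Beltrami coefficients converge almost everywhere \cite{Ahlfors}. Hence $q\mapsto W_q^{-1}\in\CK$ is continuous for the product topology.

Now choose $q$ recursively. Given $q_2,\dots,q_{k-1}$, complete them in any way to a sequence $q^{(k)}$, and choose $q_k\in\CK_k$ within $1/k$ of $W_{q^{(k)}}^{-1}$. Since $q^{(k)}\to q$, we obtain
\begin{equation}\label{fixed}
q_k\to W_q^{-1}\quad\text{uniformly on }\BR .
\end{equation}
We fix this $q$ and omit it from the subscripts.

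\smallskip
\emph{Step 4: conclusion.} The map $F=G\circ\Psi\circ W^{-1}\colon\BD\to Y$ is smooth and has $\CT(F)<\infty$, since $\Psi\circ W^{-1}$ is conformal. To see that it extends $f$, let $z_i\in\BD$ tend to $e^{2\pi i\theta_\infty}$. We have to show that $G(\Psi(z_i))\to f(W(\theta_\infty))$.

Let $\theta_i\to\theta_\infty$ and $s_i$ be the coordinates of $z_i$ on the universal cover, and let $z_i\in\mathcal R_{k_i}$. Choose an interval $[v_i^-,v_i^+]$ of generation $k_i$ containing $s_i$. By \eqref{lines} and \eqref{fixed}, the distance from $W(\theta_i)$ to $[p(v_i^-),p(v_i^+)]$ tends to $0$. By Lemma \ref{dyadic}, therefore,
\[
\xi_{v_i^-}\to f(W(\theta_\infty)).
\]
Next choose $v_i$ with $\Phi(z_i)\in\Pi_{v_i}$. Lemma \ref{comb} gives $\dist(s_i,v_i)\to0$, so $|\xi_{v_i}-\xi_{v_i^-}|\to0$. Finally, $|G(\Psi(z_i))-\xi_{v_i}|\to0$ by \eqref{tongue}. This proves Proposition \ref{prop-one}, and with it Theorem \ref{main}.
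\end{proof}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. Ahlfors, \emph{Lectures on quasiconformal mappings}, 2nd ed., Amer. Math. Soc., 2006.

\bibitem{BH1} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017).

\bibitem{BH2} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps II: negatively curved manifolds}, arXiv:1702.04369.

\bibitem{Bishop} C. Bishop, \emph{Constructing entire functions by quasiconformal folding}, Acta Math. 214 (2015).

\bibitem{Cheng} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{DW} W.-Y. Ding and Y. Wang, \emph{Harmonic maps of complete noncompact Riemannian manifolds}, Internat. J. Math. 2 (1991).

\bibitem{DT} D. M. Duc and T. T. Truong, \emph{Approximate solutions to the Dirichlet problem for harmonic maps between hyperbolic spaces}, arXiv:0704.0087.

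\bibitem{GS} S. Gupta and G. Sau, \emph{On harmonic maps from the complex plane to hyperbolic 3-space}, arXiv:2404.06354.

\bibitem{GW} S. Gupta and M. Wolf, \emph{Quadratic differentials, half-plane structures, and harmonic maps to trees}, Comment. Math. Helv. 91 (2016).

\bibitem{Ham} R. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.

\bibitem{HTTW} Z.-C. Han, L.-F. Tam, A. Treibergs and T. Wan, \emph{Harmonic maps from the complex plane into surfaces with nonpositive curvature}, Comm. Anal. Geom. 3 (1995).

\bibitem{KZ} D. Kalaj and D. Zhong, \emph{Hyperbolic harmonic extensions of circle homeomorphisms}, arXiv:2612.25698.

\bibitem{Lax} P. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956).

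\bibitem{LM} M. Lemm and V. Markovic, \emph{Heat flows on hyperbolic spaces}, J. Differential Geom. 108 (2018).

\bibitem{LT1} P. Li and L.-F. Tam, \emph{The heat equation and harmonic maps of complete manifolds}, Invent. Math. 105 (1991).

\bibitem{LT2} P. Li and L.-F. Tam, \emph{Uniqueness and regularity of proper harmonic maps}, Ann. of Math. 137 (1993); \emph{II}, Indiana Univ. Math. J. 42 (1993).

\bibitem{Mal} B. Malgrange, \emph{Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution}, Ann. Inst. Fourier 6 (1956).

\bibitem{M1} V. Markovic, \emph{Harmonic maps between 3-dimensional hyperbolic spaces}, Invent. Math. 199 (2015).

\bibitem{M2} V. Markovic, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017).

\bibitem{Minsky} Y. Minsky, \emph{Harmonic maps, length, and energy in Teichm\"uller space}, J. Differential Geom. 35 (1992).

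\bibitem{PS} P. Pankka and J. Souto, \emph{Harmonic extensions of quasiregular maps}, arXiv preprint, 2017.

\bibitem{RS} J. M. Riestenberg and P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.

\bibitem{STW} Y. Shi, L.-F. Tam and T. Wan, \emph{Harmonic maps on hyperbolic spaces with singular boundary value}, J. Differential Geom. 51 (1999).

\bibitem{Tosic} O. To\v si\'c, \emph{Harmonic projections in negative curvature II: large convex sets}, arXiv:2310.05796.

\bibitem{WA} T. Wan and T. Au, \emph{Parabolic constant mean curvature spacelike surfaces}, Proc. Amer. Math. Soc. 120 (1994).

\end{thebibliography}

\end{document}
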